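\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\jump}[1]{[\![#1]\!]}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}

\title[The relaxed Muskat problem with unstable data]{Well-posedness of the relaxed Muskat problem with Rayleigh--Taylor unstable initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
When the Rayleigh--Taylor condition fails, the Muskat problem is ill-posed as an interface problem and has infinitely many weak solutions. We show that Otto's relaxation, with its entropy condition, restores well-posedness for two fluids of arbitrary viscosities. Every smooth unstable graph opens into a Lipschitz mixing zone. Under an explicit condition on the data, which for equal viscosities says that the slope is less than $2\sqrt2$, this local solution is the only entropy solution, is H\"older stable, and is the limit of vanishing diffusion. Finally, global entropy solutions with data of any size converge to one and the same rarefaction wave.
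\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Two incompressible fluids which fill a porous medium, and which are separated by a curve $\Gamma(t)$, move according to the Muskat equations
\begin{subequations}\label{muskat}
\begin{alignat}{2}
\mu^\pm u^\pm+\nabla p^\pm&=-\rho^\pm e_2\qquad&&\text{in }\Omega^\pm(t),\\
\dv u^\pm&=0&&\text{in }\Omega^\pm(t),\\
\jump{p}&=0&&\text{on }\Gamma(t),\\
\mathcal V(\Gamma(t))&=u^\pm\cdot n&&\text{on }\Gamma(t).
\end{alignat}
\end{subequations}
Here $\mu^\pm$ and $\rho^\pm$ are the viscosities and densities, $n$ is the unit normal pointing into $\Omega^+(t)$, $\mathcal V$ is the normal velocity, and $\jump f=f^+-f^-$.

Cheng, Granero-Belinch\'on \& Shkoller \cite{CGS} developed an $H^2$ theory for \eqref{muskat} which allows different viscosities. Like all Sobolev well-posedness results for \eqref{muskat}, it requires the Rayleigh--Taylor sign condition. With the opposite sign the fluids are expected to finger and mix at once. One would like to know whether the initial interface still determines the coarse-grained flow. Otto \cite{Otto} proposed a system for that flow, together with an entropy condition. We prove existence, uniqueness and stability theorems for it.

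\subsection{Darcy's law in a mixture}
Let $+$ denote the heavier fluid. After choosing units and subtracting a hydrostatic pressure, we may assume that
\[
\rho^\pm=\pm1,\qquad \mu^\pm=\frac1{1\pm A},\qquad -1<A<1 .
\]
An imposed vertical flow is removed by passing to a moving frame, which changes only the effective densities. So the viscous fingering problem of Saffman \& Taylor \cite{ST} is included.

In the relaxed problem the fluids may coexist, with volume fractions $(1\pm s)/2$. They share one pressure, and each moves with its own Darcy velocity $v^\pm=-(1\pm A)(\nabla p\pm e_2)$. Let $u=\frac{1+s}2v^++\frac{1-s}2v^-$ be the total velocity, and set
\[
\kappa=1-A^2,\qquad k(s)=1+As,\qquad F(s)=\frac{s+A}{k(s)},\qquad G(s)=-\frac{\kappa(1-s^2)}{k(s)} .
\]
Conservation of each fluid gives the case $\nu=0$ of
\begin{subequations}\label{relaxed}
\begin{align}
\partial_ts+\dv\big(F(s)u+G(s)e_2\big)&=\nu\Delta s,\label{relaxedA}\\
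k(s)^{-1}u+F(s)e_2&=-\nabla p,\label{relaxedB}\\
\dv u&=0 .\label{relaxedC}
\end{align}
\end{subequations}
The term with $\nu\ge0$ is a diffusive regularization. For equal viscosities, $A=0$ and \eqref{relaxedA} reads $\partial_ts+\dv(su)+\partial_2(s^2)=\nu\Delta s$. Since $F(\pm1)=\pm1$ and $G(\pm1)=0$, the system with $\nu=0$ reduces to \eqref{muskat} when $s$ takes only the values $\pm1$.

\subsection{Entropy solutions in the periodic geometry}
Let $\T=\R/2\pi\mathbb Z$, $\Omega=\T\times\R$ and $s_*=\sgn x_2$. A \emph{configuration} is a measurable function $s:\Omega\to[-1,1]$ with $s-s_*\in L^1(\Omega)$. Thus the heavy fluid is on top. By Lemma \ref{hodge}, each configuration has a unique velocity $u\in L^2(\Omega)$ satisfying \eqref{relaxedB} and \eqref{relaxedC}.

An \emph{entropy solution} on $[0,T]$ is a family of configurations, with $s-s_*\in C([0,T];L^1(\Omega))$ and $\nu\nabla s\in L^2(\Omega\times(0,T))$, such that
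\begin{equation}\label{entropy}
\partial_t\Phi(s)+\dv\big(F_\Phi(s)u+G_\Phi(s)e_2\big)\le\nu\Delta\Phi(s)-\nu\Phi''(s)|\nabla s|^2
\end{equation}
in the sense of distributions, for every convex $\Phi\in C^2([-1,1])$. Here $F_\Phi'=\Phi'F'$ and $G_\Phi'=\Phi'G'$. The choices $\Phi(s)=\pm s$ give \eqref{relaxedA}. The only other entropy that we use is $G$ itself.

\subsection{The Rayleigh--Taylor condition}
To a velocity $u$ we associate the field
\[
B=\kappa e_2-Au .
\]
On a sharp interface, Darcy's law gives
\[
RT:=\jump{\partial p/\partial n}=-\frac2\kappa\,B\cdot n .
\]
The normal flux $s\mapsto(F(s)u+G(s)e_2)\cdot n$ has second derivative $2\kappa k(s)^{-3}B\cdot n$. Hence a smooth solution of \eqref{muskat} is an admissible shock for \eqref{relaxedA} exactly when $RT\ge0$. On sharp interfaces, the entropy condition is the Rayleigh--Taylor condition.

Our initial data are
\[
s_0=\sgn\big(x_2-h_0(x_1)\big),\qquad h_0\in C^\infty(\T).
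\]
We write $\Gamma_0$ for the graph of $h_0$, $\Omega_0^\pm$ for its two sides, and $u_0$, $B_0$ for the corresponding fields. We call $h_0$ \emph{unstable} if $RT<0$ on all of $\Gamma_0$, and we then set
\begin{equation}\label{Lambda}
\Lambda=\frac{\|B_0\|_{L^\infty(\Omega)}}{\min_{\Gamma_0}B_0\cdot n}\ \ge1 .
\end{equation}
If $A=0$, then $B_0=e_2$, every graph is unstable, and $\Lambda^2=1+\|h_0'\|_{L^\infty}^2$. For general $A$, graphs that are small in $H^3$ are unstable, with $\Lambda$ close to $1$.

\subsection{Prior results}
In the stable regime, local well-posedness with a viscosity jump is known in all subcritical Sobolev spaces \cite{NP}; see also \cite{MP}. Global results for data of limited size are in \cite{CGS,GGPS}. Stable solutions can leave the stable regime in finite time \cite{CCFGL}, and the unstable interface problem is ill-posed \cite{SCH,CG}.

Weak solutions are far from unique. C\'ordoba, Faraco \& Gancedo \cite{CFG11} introduced convex integration to this problem, and Sz\'ekelyhidi \cite{Sz} constructed infinitely many mixing solutions from the flat unstable interface. Castro, C\'ordoba \& Faraco \cite{CCF} did so for interfaces in $H^5$. Further constructions appear in \cite{FS,NS,CFM} and, with a viscosity jump, in \cite{Mengual,LM}. In these constructions even the coarse-grained density is not unique, since the mixing zone can be opened at different speeds.

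Otto \cite{Otto} arrived at \eqref{relaxed} and \eqref{entropy} by relaxing a time discretization of the gradient flow structure of \eqref{muskat}. For the flat interface he identified the limit with a one-dimensional rarefaction wave.

The work closest to ours is that of Castro, Faraco \& Gebhard \cite{CFG}. For equal viscosities, they showed that maximal dissipation of potential energy among subsolutions leads to the same system, and they constructed an entropy solution when $h_0$ is real analytic. To our knowledge, existence for non-analytic interfaces, existence for curved interfaces with a viscosity jump, and uniqueness for any curved interface have all remained open.

\subsection{Well-posedness for unstable data}
The difficulty is that the mixing zone has width of order $t$. The linearized operator therefore has size $1/t$, which is not integrable at $t=0$.

For existence we follow the characteristics of \eqref{relaxedA}. In these coordinates no derivative is lost, and the equation is a singular ordinary differential equation in a Banach space. We solve it by a contraction near an approximate solution of high order. This is the usual approach to Fuchsian equations, and high-order approximations were used for multidimensional rarefaction waves by Alinhac \cite{Al}. A description of the mixing zone by its level curves is also the basis of \cite{CFG}.

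For uniqueness we use the relative entropy method of Dafermos \cite{Da} and DiPerna \cite{Di}. It was applied to multidimensional rarefaction waves of gas dynamics in \cite{CC,FK}, where the singular term has a good sign. Here that term also contains the Rayleigh--Taylor instability, and it has no sign. We show that the relative entropy grows at most like $t^\gamma$, with an explicit $\gamma$. It is also $O(t)$ for every entropy solution with the same data, so it vanishes if $\gamma<1$. The bound on $\gamma$ rests on the orthogonality relation \eqref{orth}, which for $A=0$ is the one behind the relaxations in \cite{CFG11,Sz}. The moment computation of Section \ref{sec:global} is related to the bounds on mixing zones in \cite{Otto,MO}.

\section{Statement of the main theorems}

We write $\tau=(1,h_0')$ and $N=(-h_0',1)$, so that $n=N/|N|$ on $\Gamma_0$.

\begin{theorem}[Local existence for smooth unstable data]\label{thm:exist}
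Let $|A|<1$, and let $h_0\in C^\infty(\T)$ be unstable. There are $T\in(0,1]$ and an entropy solution $\bar s$ of \eqref{relaxed} on $[0,T]$, with $\nu=0$ and $\bar s(0)=s_0$. It is locally Lipschitz for $t>0$, and
\[
\|\bar u(t)\|_{L^\infty}+t\|\nabla\bar s(t)\|_{L^\infty}+t\|\nabla\bar u(t)\|_{L^\infty}\le C .
\]
The mixing zone $\{|\bar s|<1\}$ is foliated by the level curves $\{\bar s=r\}$, $|r|<1$, and these are graphs of the form
\begin{equation}\label{levels}
x_2=h_0(x_1)+t\big(F'(r)\,u_0\cdot N+G'(r)\big)+O(t^2).
\end{equation}
\end{theorem}

In particular, the mixing zone has normal width $2|RT|\,t+O(t^2)$. The proof is given in Sections \ref{sec:approx} and \ref{sec:exist}. Our main result is that this solution is the only one.

\begin{theorem}[Uniqueness and stability]\label{thm:unique}
In the setting of Theorem \ref{thm:exist}, suppose that $\Lambda<3$, and let
\[
\gamma=\frac12\max_{0\le\lambda\le1}(\Lambda\lambda-\lambda^2)\in\Big[\frac18,1\Big).
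\]
Let $s$ be any entropy solution on $[0,T]$, with any $\nu\ge0$ and any initial configuration. Set $\varepsilon=\|s(0)-s_0\|_{L^1}+\nu$. Then, for $0\le t\le T$,
\begin{equation}\label{stability}
\|s(t)-\bar s(t)\|_{L^2}^2+\|u(t)-\bar u(t)\|_{L^2}^2\le C\big(\varepsilon+t^\gamma\varepsilon^{1-\gamma}\big),
\end{equation}
where $C$ depends only on $A$ and $h_0$. In particular, $\bar s$ is the only entropy solution with $\nu=0$ and initial datum $s_0$, and solutions of the diffusive problem with this datum converge to it as $\nu\to0$.
\end{theorem}

For equal viscosities the hypothesis is $\|h_0'\|_{L^\infty}<2\sqrt2$. No regularity is assumed of the competing solution or of its initial datum. The proof is given in Section \ref{sec:unique}.

Our last result concerns large times and arbitrary data. The flat rarefaction wave $s^\flat$ has zero velocity. It is defined by
\[
G'(s^\flat)=x_2/t\qquad\text{for }-2(1+A)t<x_2<2(1-A)t,
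\]
and by $s^\flat=s_*$ elsewhere. The potential energy released by a solution $s$ is
\[
\cE(t)=\int_\Omega x_2\,\big(s_*-s(t)\big)\,dx\ \ge0 .
\]

\begin{theorem}[Convergence to the rarefaction wave for large data]\label{thm:global}
Let $|A|<1$ and $\nu\ge0$. Let $s$ be an entropy solution on $[0,\infty)$ with $\cE(0)<\infty$, and set $Q(t)=1+\cE(0)+\nu+\nu\log t$. Then, for $t\ge1$,
\[
\|s(t)-s^\flat(t)\|_{L^2}^2+\|u(t)\|_{L^2}^2\le C\,Q(t),\qquad
0\le\cE(t)-\frac{8\pi}3(1-A^2)\,t^2\le C\,t\,Q(t),
\]
where $C$ depends only on $A$. If $\nu=0$ and $s(0)=s_*$, then $s=s^\flat$ for all time.
\end{theorem}

In the variables $(x_1,x_2/t)$, the solution therefore converges in $L^2$ to a universal profile, at the rate $t^{-1/2}$ when $\nu=0$. The proof is given in Section \ref{sec:global}.

\begin{remark}
The proof of Theorem \ref{thm:exist} uses finitely many derivatives of $h_0$. Their number depends only on $A$, $\|h_0'\|_{L^\infty}$, $\|u_0\|_{L^\infty}$ and $\min B_0\cdot n$. We have not tried to optimize it.
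\end{remark}

\begin{remark}
We do not know whether the restriction $\Lambda<3$ is necessary. For $\Lambda\ge3$, our proof gives uniqueness only among entropy solutions with $\|s(t)-\bar s(t)\|_{L^2}^2=o(t^\gamma)$ as $t\to0$. We do not treat interfaces on which $RT$ changes sign. We also do not prove global existence for $\nu=0$. The bounds of Theorem \ref{thm:global} are, however, uniform as $\nu\to0$.
\end{remark}

\subsection{Notation}
Integrals and norms with no specified domain are taken over $\Omega$, and $\|\cdot\|$ is the $L^2$ norm. We write
\[
m=F(s)u+G(s)e_2,\qquad c=F'(s)u+G'(s)e_2
\]
for the flux and the characteristic velocity. A bar on $k$, $m$, $c$ or $B$ means that it is computed from $\bar s$ and $\bar u$. For a function $\Phi$ we set $\Phi(s|\bar s)=\Phi(s)-\Phi(\bar s)-\Phi'(\bar s)(s-\bar s)$.

For vectors, $v\times w=v_1w_2-v_2w_1$. The one-form $v\times dx$ is closed if and only if $\dv v=0$, and $v\cdot dx$ is closed if and only if $\curl v=0$. Closedness is understood in the sense of distributions, and it is preserved by bi-Lipschitz changes of variables. Finally, $S(r)=\max\{-1,\min\{r,1\}\}$ and $H^\infty=\bigcap_jH^j$.

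\section{The Eulerian and Lagrangian formulations}

\subsection{The difference of two flows}
Direct computation gives
\begin{equation}\label{second}
F''=-\frac{2A\kappa}{k^3},\qquad G''=\frac{2\kappa^2}{k^3},\qquad d_*:=2\pi\int_{-1}^1(G')^2\,ds=\frac{16\pi}3\kappa .
\end{equation}
Let $s$ and $\bar s$ be two configurations, with $\bar u\in L^\infty$. We set
\[
\zeta=\frac{s-\bar s}{\bar k\sqrt k},\qquad w=\frac{u-\bar u}{\sqrt k}.
\]
Then
\begin{equation}\label{algebra}
F(s)-F(\bar s)=\frac{\kappa\zeta}{\sqrt k},\qquad F(s|\bar s)=-A\kappa\zeta^2,\qquad G(s|\bar s)=\kappa^2\zeta^2 .
\end{equation}
The relative entropy is
\[
\cH=\int G(s|\bar s)=\kappa^2\|\zeta\|^2 .
\]
It is comparable to $\|s-\bar s\|^2$, with constants depending only on $A$.

\begin{lemma}\label{lem:diff}
We have
\begin{gather}
\int w\cdot(w+\zeta\bar B)=0,\qquad\|2w+\zeta\bar B\|=\|\zeta\bar B\|,\qquad\|w\|\le\|\zeta\bar B\|,\label{orth}\\
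m-\bar m-(s-\bar s)\bar c-F(\bar s)(u-\bar u)=\kappa\,\zeta\,(w+\zeta\bar B).\label{flux}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{algebra},
\[
\frac uk-\frac{\bar u}{\bar k}+\big(F(s)-F(\bar s)\big)e_2=\frac{w+\zeta\bar B}{\sqrt k}.
\]
This field is in $L^2$, and it is curl-free by \eqref{relaxedB}. Hence it is orthogonal to the divergence-free field $u-\bar u=\sqrt k\,w$. This is the first statement in \eqref{orth}, and the other two follow from it.

The left side of \eqref{flux} equals $(F(s)-F(\bar s))(u-\bar u)+F(s|\bar s)\bar u+G(s|\bar s)e_2$. Inserting \eqref{algebra} gives the right side.
\end{proof}

\subsection{The balance laws}
Let $s$ be an entropy solution. Applying \eqref{orth} with $\bar s=s_*$ shows that $u$, and hence $m$, is bounded in $L^2$ on bounded time intervals. We test with cutoffs $\chi(x_2/R)$, where $\chi=1$ near $0$. Their gradients tend to zero in $L^2$ as $R\to\infty$.

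Let $\vartheta$ be a Lipschitz function of $(x,t)$ which equals a constant for large positive $x_2$ and a constant for large negative $x_2$. From \eqref{relaxedA} we obtain
\begin{equation}\label{weak}
\frac d{dt}\int(s-s_*)\vartheta=\int(s-s_*)\partial_t\vartheta+\int(m-\nu\nabla s)\cdot\nabla\vartheta .
\end{equation}

Next, take $\Phi=G$ in \eqref{entropy} and set $\cG(t)=\int G(s)\le0$. The only flux that survives as $R\to\infty$ is $2\pi\big(G_\Phi(1)-G_\Phi(-1)\big)=d_*$. Therefore
\begin{equation}\label{Gineq}
\frac{d\cG}{dt}\le-d_*-\nu\int G''(s)|\nabla s|^2
\end{equation}
in the sense of distributions in time. Equality holds for locally Lipschitz solutions with $\nu=0$.

\subsection{The Lagrangian formulation}
We label the characteristics by $(a,r)\in\T\times\R$. The characteristic with label $(a,r)$ carries the value $s=S(r)$ and starts at
\[
X_0(a,r)=\big(a,\ h_0(a)+r-S(r)\big).
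\]
The map $X_0$ collapses the strip $|r|\le1$ onto $\Gamma_0$. It sends $\{\pm r>1\}$ diffeomorphically onto $\Omega_0^\pm$.

In label variables we write $k$ for $k(S(r))$. We look for a map $X(a,r,t)$, with $X(\cdot,0)=X_0$, and a velocity $U(\cdot,t)\in L^2$ such that
\begin{subequations}\label{lagr}
\begin{gather}
\partial_tX=F'(S)U+G'(S)e_2,\label{lagrA}\\
U\times dX\quad\text{and}\quad P\cdot dX\quad\text{are closed, where }P=k^{-1}U+F(S)e_2 .\label{lagrB}
\end{gather}
\end{subequations}
Here $d$ acts in $(a,r)$. If $X(\cdot,t)$ is bi-Lipschitz, then \eqref{lagrB} says that $U\circ X^{-1}$ is the velocity of the configuration $S\circ X^{-1}$.

\section{The approximate problem}\label{sec:approx}

We solve \eqref{lagr} to arbitrary order in $t$. Let $\cP$ be the class of functions that belong to $H^\infty$ on each of the sets $\{r<-1\}$, $\{|r|<1\}$ and $\{r>1\}$. Let $\cP_c$ consist of the continuous ones. We call a form $f=f_1\,da+f_2\,dr$ \emph{regular} if $f_1\in\cP_c$ and $f_2\in\cP$. The coefficient of $df$ then belongs to $\cP$.

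\subsection{The leading order}
By Lemma \ref{hodge}, $u_0\in H^\infty(\Omega_0^\pm)$. The quantities
\[
u_0\times\tau=-u_0\cdot N\qquad\text{and}\qquad\big(k(s_0)^{-1}u_0+F(s_0)e_2\big)\cdot\tau
\]
have the same traces on the two sides of $\Gamma_0$.

For $|r|>1$ we set $U_0=u_0\circ X_0$. For $|r|\le1$ we define $U_0$ by requiring that $U_0\times\tau$ and $P_0\cdot\tau$ equal these common traces, where $P_0=k^{-1}U_0+F(S)e_2$. Then $U_0\in\cP_c$, and $(X_0,U_0)$ satisfies \eqref{lagrB}. We let
\[
X_1=F'(S)U_0+G'(S)e_2 .
\]

In the strip $|r|<1$, the quantity $U_0\cdot N=u_0\cdot N$ does not depend on $r$. By \eqref{second},
\begin{equation}\label{opening}
\tau\times\partial_rX_1=\partial_r(X_1\cdot N)=\kappa^{-1}G''(r)\,B_0\cdot N>0 .
\end{equation}
This is where the instability of $h_0$ is used.

Let $\mathsf B=\kappa e_2-AU_0$, and note that $k^{-1}\mathsf B=e_2-AP_0$. In the strip, both $\mathsf B\cdot N$ and $k^{-1}\mathsf B\cdot\tau$ are independent of $r$. So $|\mathsf B|$ is monotone in $r$ there, and
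\begin{equation}\label{Bbound}
\|\mathsf B\|_{L^\infty}\le\|B_0\|_{L^\infty},\qquad\mathsf B\cdot N=B_0\cdot N\quad\text{for }|r|\le1 .
\end{equation}

\subsection{The higher orders}

\begin{lemma}\label{lem:degenerate}
If $f$ and $g$ are regular forms, there is $U\in\cP_c$ such that $U\times dX_0+f$ and $k^{-1}U\cdot dX_0+g$ are closed.
\end{lemma}

\begin{proof}
Choose $\phi\in\cP_c$ with $\partial_r\phi=f_2$ in the strip. Replacing $f$ by $f-d\phi$, we may assume that $f_2=0$ in the strip. In the same way, we may assume that $g_2=0$ there.

On $\{|r|>1\}$, the forms $f$ and $g$ are pullbacks by $X_0$ of forms $\tilde f,\tilde g\in H^\infty(\Omega_0^\pm)$. Lemma \ref{hodge} gives $v\in H^\infty(\Omega_0^\pm)$ such that
\[
v\times dx+\tilde f\qquad\text{and}\qquad k(s_0)^{-1}v\cdot dx+\tilde g
\]
are closed on $\Omega$. In particular, their values on $\tau$ have the same traces from the two sides of $\Gamma_0$. Call these traces $\alpha(a)$ and $\beta(a)$.

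Set $U=v\circ X_0$ for $|r|>1$. In the strip, define $U$ by
\[
U\times\tau=\alpha-f_1,\qquad k^{-1}U\cdot\tau=\beta-g_1 .
\]
Since $f_1$ and $g_1$ are continuous, $U\in\cP_c$. The two forms in the statement equal $\alpha\,da$ and $\beta\,da$ in the strip. They are closed on each of the three pieces, and their $da$ components are continuous. Hence they are closed.
\end{proof}

Suppose that $j\ge1$, and that $U_0,\dots,U_{j-1}$ and $X_0,\dots,X_j$ have been found. Set $P_i=k^{-1}U_i$ for $i\ge1$. The forms
\[
f=\sum_{i<j}U_i\times dX_{j-i},\qquad g=\sum_{i<j}P_i\cdot dX_{j-i}
\]
are regular. Let $U_j$ be given by Lemma \ref{lem:degenerate}, and let $X_{j+1}=F'(S)U_j/(j+1)$. For $M\ge1$ we define
\[
X^M=\sum_{j\le M}t^jX_j,\qquad U^M=\sum_{j<M}t^jU_j,\qquad P^M=k^{-1}U^M+F(S)e_2 .
\]
The pair $(X^M,U^M)$ satisfies \eqref{lagrA} exactly. The coefficients of $t^j$, $j<M$, in the forms of \eqref{lagrB} are closed by construction. Hence
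\begin{equation}\label{residual}
U^M\times dX^M-t^Mf^M\qquad\text{and}\qquad P^M\cdot dX^M-t^Mg^M\qquad\text{are closed,}
\end{equation}
where $f^M$ and $g^M$ are polynomials in $t$ whose coefficients are regular forms.

\section{Proof of Theorem \ref{thm:exist}: Local existence}\label{sec:exist}

\subsection{The rescaled labels}
For $0<t\le1$ we use the coordinates
\[
\xi_1=\frac at,\qquad\xi_2=S(r)+\frac{r-S(r)}t
\]
on the cylinder of circumference $2\pi/t$. Note that $S(r)=S(\xi_2)$. The derivatives $D_i=\partial/\partial\xi_i$ are $D_1=t\partial_a$, and $D_2=\partial_r$ in the strip, $D_2=t\partial_r$ outside it.

We write $\cX_t$ and $\cY_t$ for the spaces \eqref{norms} in these coordinates, and $|f|_t$ for the corresponding norm of a form. For different $t$, these are the same spaces of functions of $(a,r)$, with equivalent norms. The $\cY_t$ norm involves at most three derivatives, and the measures $d\xi_1$ and $d\xi$ decrease as $t$ increases. Hence
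\begin{equation}\label{compare}
\|V\|_{\cY_t}\le(t/t')^3\,\|V\|_{\cY_{t'}}\qquad\text{for }0<t'\le t .
\end{equation}

Let $Z=X^M/t$. By \eqref{opening}, uniformly in the labels,
\begin{equation}\label{jacobian}
D_1Z=\tau+O(t),\qquad
\det DZ=\begin{cases}\kappa^{-1}G''(r)\,B_0\cdot N+O(t),&|r|<1,\\1+O(t),&|r|>1 .\end{cases}
\end{equation}
Moreover $D_2Z$ equals $\partial_rX_1+O(t)$ in the strip and $e_2+O(t)$ outside it. Each further application of $D_1$ produces a factor $t$. Consequently there is a constant $K$, \emph{independent of $M$}, and a time $T_M>0$, such that for $t\le T_M$,
\begin{equation}\label{K}
\sum_{j\le2}\big\|D_1^j\big(DZ,\,U^M,\,DU^M\big)\big\|_{L^\infty}\le K,\qquad\det DZ\ge\frac1K,\qquad D_1Z\cdot e_1\ge\frac12 .
\end{equation}

By the last inequality, $Z$ maps each circle $\{\xi_2=\text{const}\}$ onto a graph. At a fixed horizontal position, the height of this graph increases with $\xi_2$ at the rate $\det DZ/(D_1Z\cdot e_1)$, which is bounded below. So $Z$ is a bi-Lipschitz homeomorphism of the cylinder, and Lemma \ref{elliptic} applies to it.

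\subsection{The fixed-point argument}
We look for a solution of \eqref{lagr} of the form $U=U^M+V$, $X=X^M+tR$. Equation \eqref{lagrA} holds if
\begin{equation}\label{R}
R(t)=\frac1t\int_0^tF'(S)\,V(t')\,dt',
\end{equation}
where the integral is taken at fixed $(a,r)$. By \eqref{residual}, condition \eqref{lagrB} says that $V\times dZ+f$ and $k^{-1}V\cdot dZ+g$ are closed, with
\begin{equation}\label{fg}
f=(U^M+V)\times dR+t^{M-1}f^M,\qquad g=(P^M+k^{-1}V)\cdot dR+t^{M-1}g^M .
\end{equation}
Given $V$, we define $R$, $f$ and $g$ by \eqref{R} and \eqref{fg}. We let $\mathcal TV(t)$ be the field that Lemma \ref{elliptic} associates with $Z(t)$, $f(t)$ and $g(t)$. We need a fixed point of $\mathcal T$.

Let $\ell=M-2>2$. We work in the Banach space of continuous maps $V:(0,T]\to\cY_1$ for which
\[
[V]=\sup_{0<t\le T}t^{-\ell}\,\|V(t)\|_{\cY_t}<\infty .
\]
Lemma \ref{elliptic}, applied to differences, shows that $\mathcal TV$ is continuous in $t$. From \eqref{compare} and \eqref{R},
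\begin{equation}\label{Rbound}
\|R(t)\|_{\cY_t}\le\frac Ct\int_0^t\Big(\frac t{t'}\Big)^3(t')^{\ell}\,dt'\ [V]=\frac C{\ell-2}\,t^\ell\,[V],
\end{equation}
where $C$ depends only on $A$.

For Lipschitz fields $W$ and $R$,
\[
d(W\times dR)=(D_1W\times D_2R-D_2W\times D_1R)\,d\xi_1\wedge d\xi_2,
\]
and the same formula holds with the dot product. No second derivative of $R$ appears. Since $\cX_t$ is an algebra, \eqref{K} gives
\[
\big|(U^M+V)\times dR\big|_t+\big|(P^M+k^{-1}V)\cdot dR\big|_t\le C(K,A)\big(1+\|V\|_{\cY_t}\big)\|R\|_{\cY_t}.
\]
Since $d\xi\le t^{-2}\,da\,dr$, the residual terms in \eqref{fg} have norm $O(t^{M-2})=O(t^\ell)$. Combining these bounds with \eqref{Rbound} and Lemma \ref{elliptic}, we obtain
\begin{align*}
[\mathcal TV]&\le\frac{C_1}{\ell-2}\big(1+T^\ell[V]\big)[V]+C_M,\\
[\mathcal TV-\mathcal TV']&\le\frac{C_1}{\ell-2}\big(1+T^\ell[V]+T^\ell[V']\big)[V-V'] .
\end{align*}
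Here $C_1$ depends only on $K$ and $A$, and so not on $M$.

We first fix $M$ so that $\ell-2\ge4C_1$. We then choose $T\le T_M$ so that $2C_MT^\ell\le1$. With these choices $\mathcal T$ is a contraction of the ball $\{[V]\le2C_M\}$. Its fixed point gives a solution of \eqref{lagr}.

\subsection{Return to Eulerian variables}
Since $\cX_t\subset L^\infty$, the functions $R$, $DR$, $V$ and $DV$ are $O(t^\ell)$ uniformly. After decreasing $T$, the map $X/t=Z+R$ satisfies \eqref{jacobian}, and it is a bi-Lipschitz homeomorphism for the same reason as $Z$. We define
\[
\bar s=S\circ X^{-1},\qquad\bar u=U\circ X^{-1}.
\]
By \eqref{lagrB}, $\bar u$ is the velocity of $\bar s$. By \eqref{lagrA}, $\bar s$ is locally Lipschitz for $t>0$ and
\begin{equation}\label{transport}
\partial_t\bar s+\bar c\cdot\nabla\bar s=0\quad\text{almost everywhere.}
\end{equation}
Since $\dv\bar u=0$, the chain rule gives \eqref{entropy} with equality.

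The gradient bounds follow from \eqref{K}. Formula \eqref{levels} follows from $X=X_0+tX_1+O(t^2)$. It implies that $\|\bar s(t)-s_0\|_{L^1}\le Ct$, so the initial datum is attained. This proves Theorem \ref{thm:exist}.\qed

\medskip
We record the consequences needed in the next section. Let $\Theta=G'(\bar s)$. Outside the mixing zone, $\nabla\Theta=0$. Inside it, \eqref{jacobian} gives
\[
\nabla\Theta\circ X=\frac{\kappa N}{t\,B_0\cdot N}+O(1).
\]
Also $\bar B\circ X=\mathsf B+O(t)$. By \eqref{Bbound} and \eqref{Lambda}, in the mixing zone,
\begin{equation}\label{key}
\bar B\cdot\nabla\Theta\ge\frac\kappa t-C,\qquad\|\bar B\|_{L^\infty(\Omega)}\,|\nabla\Theta|\le\frac{\kappa\Lambda}t+C .
\end{equation}
The mixing zone has area $O(t)$, so $\|\nabla\Theta\|^2\le C/t$.

\section{Proof of Theorem \ref{thm:unique}: Uniqueness and stability}\label{sec:unique}

\subsection{The relative entropy inequality}

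\begin{lemma}\label{lem:relative}
For every entropy solution $s$, the relative entropy $\cH$ with respect to $\bar s$ satisfies
\begin{equation}\label{Hineq}
\frac{d\cH}{dt}\le\Big(\frac\gamma t+C\Big)\cH+\frac{C\nu}t
\end{equation}
in the sense of distributions on $(0,T)$.
\end{lemma}

\begin{proof}
We write $\cH=\cG-\bar\cG-\int(s-\bar s)\Theta$, where $\bar\cG=\int G(\bar s)$. We apply \eqref{Gineq} to $s$ and, with equality, to $\bar s$. We apply \eqref{weak} with $\vartheta=\Theta$ to both solutions. Since $\partial_t\Theta=-\bar c\cdot\nabla\Theta$ by \eqref{transport}, this gives
\[
\frac{d\cH}{dt}\le-\int\nabla\Theta\cdot\big(m-\bar m-(s-\bar s)\bar c\big)+\nu\int\big(\nabla s\cdot\nabla\Theta-G''(s)|\nabla s|^2\big).
\]
The last term is at most $C\nu\|\nabla\Theta\|^2\le C\nu/t$.

The field $F(\bar s)\nabla\Theta$ is the gradient of a function of $\bar s$, and it lies in $L^2$. It is therefore orthogonal to $u-\bar u$. By \eqref{flux}, the first term above equals
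\[
-\kappa\int\zeta\,(w+\zeta\bar B)\cdot\nabla\Theta
=-\frac\kappa2\int\zeta\,(2w+\zeta\bar B)\cdot\nabla\Theta-\frac\kappa2\int\zeta^2\,\bar B\cdot\nabla\Theta .
\]
By \eqref{orth}, this is at most
\[
\frac\kappa2\Big(\|\zeta\nabla\Theta\|\,\|\zeta\bar B\|-\int\zeta^2\,\bar B\cdot\nabla\Theta\Big).
\]
Write the $L^2$ norm of $\zeta$ over the mixing zone as $\lambda\|\zeta\|$, with $0\le\lambda\le1$. By \eqref{key}, the last expression is at most
\[
\frac{\kappa^2}{2t}(\Lambda\lambda-\lambda^2)\|\zeta\|^2+C\|\zeta\|^2\le\Big(\frac\gamma t+C\Big)\cH .\qedhere
\]
\end{proof}

\subsection{The initial layer}

\begin{lemma}\label{lem:layer}
For every entropy solution $s$ and every $t_1\in(0,T]$,
\[
Y:=\sup_{t\le t_1}\|s(t)-s_0\|_{L^1}\le C(\varepsilon+t_1).
\]
\end{lemma}

\begin{proof}
Let $\theta$ be smooth, odd and nondecreasing, with $\theta=1$ on $[1,\infty)$. Set
\[
\vartheta=\theta\big((x_2-h_0(x_1))/t_1\big).
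\]
Then $(s_0-s)\vartheta\ge0$. This product equals $|s-s_0|$ outside the set $\{|x_2-h_0|<t_1\}$, whose area is $4\pi t_1$. Hence \eqref{weak} gives, for $t\le t_1$,
\[
\|s(t)-s_0\|_{L^1}\le8\pi t_1+\|s(0)-s_0\|_{L^1}+\int_0^{t_1}\!\!\int\big(|m|\,|\nabla\vartheta|+\nu|\Delta\vartheta|\big).
\]
We have $\|\nabla\vartheta\|_{L^1}\le C$, $\|\nabla\vartheta\|\le Ct_1^{-1/2}$ and $\|\Delta\vartheta\|_{L^1}\le C/t_1$.

Since $u_0$ is bounded, $|m|\le C+|u-u_0|$. Applying \eqref{orth} with reference configuration $s_0$ gives $\|u-u_0\|\le C\sqrt Y$. Therefore
\[
Y\le C(\varepsilon+t_1)+C\sqrt{t_1Y},
\]
and the claim follows.
\end{proof}

\subsection{Conclusion}
Lemma \ref{lem:layer} and the bound $\|\bar s(t)-s_0\|_{L^1}\le Ct$ give
\[
\cH(t)\le C(\varepsilon+t).
\]
This proves the required bound on $\cH$ for $t\le\varepsilon$. For $0<t_0\le t$, integration of \eqref{Hineq} yields
\[
\cH(t)\le C\Big(\frac t{t_0}\Big)^\gamma\big(\cH(t_0)+\nu\big)\le C\Big(\frac t{t_0}\Big)^\gamma(\varepsilon+t_0).
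\]
If $0<\varepsilon<t$, we take $t_0=\varepsilon$ and obtain $\cH(t)\le Ct^\gamma\varepsilon^{1-\gamma}$. If $\varepsilon=0$, we let $t_0\to0$. Since $\gamma<1$, we obtain $\cH(t)=0$.

Finally, $\|u-\bar u\|^2\le C\cH$ by \eqref{orth}. This proves \eqref{stability}.\qed

\section{Proof of Theorem \ref{thm:global}: Convergence to the rarefaction wave}\label{sec:global}

In this section we take $\bar s=s^\flat$, so that $\bar u=0$ and $\bar B=\kappa e_2$. By \eqref{algebra} and \eqref{orth},
\begin{equation}\label{flatdiss}
-\int\big(F(s)-F(s^\flat)\big)u_2=\|w\|^2\le\cH .
\end{equation}

\subsection{The potential energy}
We use \eqref{weak} with $\vartheta=R\,S(x_2/R)$, where $R$ is a large number. We have $\int_\T u_2\,dx_1=0$ for almost every $x_2$, and $\int_{\{|x_2|<R\}}\partial_2s\le4\pi$. Hence
\[
\frac d{dt}\int(s_*-s)\vartheta\le-\int_{\{|x_2|<R\}}\Big(\big(F(s)-F(s^\flat)\big)u_2+G(s)\Big)+4\pi\nu .
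\]
We integrate in time and let $R\to\infty$, using monotone convergence on the left. By \eqref{flatdiss}, $\cE$ is locally bounded, and
\begin{equation}\label{Eineq}
\cE(t_2)-\cE(t_1)\le\int_{t_1}^{t_2}\big(\|w\|^2-\cG+4\pi\nu\big)\,dt\qquad\text{for }0\le t_1\le t_2 .
\end{equation}

Both $\|w\|^2$ and $|\cG|$ are bounded by $C\|s-s_*\|_{L^1}$. For the first of these, apply \eqref{orth} with reference configuration $s_*$. Moreover $\|s-s_*\|_{L^1}\le8\pi R+\cE/R$ for every $R>0$, so $\|s-s_*\|_{L^1}\le C\sqrt\cE$. Inserting this in \eqref{Eineq} gives
\begin{equation}\label{Erough}
\cE(t)\le C\big(\cE(0)+t^2+\nu t\big).
\end{equation}

\subsection{A monotone quantity}
For the rarefaction wave, direct integration gives $\int G(s^\flat)=-d_*t$ and $\int x_2(s_*-s^\flat)=d_*t^2/2$. We define
\[
\mathcal J=\frac\cE t-\frac{d_*t}2,\qquad
\mathcal K=\int\Big(G(s)-G(s^\flat)-\frac{x_2}t\,(s-s^\flat)\Big)=(\cG+d_*t)+\mathcal J .
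\]
The integrand of $\mathcal K$ equals
\[
G(s|s^\flat)+\big(G'(s^\flat)-x_2/t\big)(s-s^\flat).
\]
The second term vanishes in the mixing zone and is nonnegative outside it, so $\cH\le\mathcal K$. By \eqref{Gineq}, $\cG+d_*t\le\cG(0)\le0$. Thus
\begin{equation}\label{chain}
0\le\cH\le\mathcal K\le\mathcal J .
\end{equation}
By \eqref{Eineq}, \eqref{flatdiss} and \eqref{chain}, in the sense of distributions,
\[
\frac{d\mathcal J}{dt}\le\frac{\|w\|^2-\mathcal K+4\pi\nu}t\le\frac{4\pi\nu}t .
\]
Consequently, for $0<t_0\le t$,
\[
\mathcal J(t)\le\frac{\cE(t_0)}{t_0}+4\pi\nu\log\frac t{t_0}.
\]

Taking $t_0=1$ and using \eqref{Erough}, we obtain $\mathcal J(t)\le CQ(t)$. Together with \eqref{chain}, \eqref{flatdiss} and the value of $d_*$ in \eqref{second}, this gives both estimates of the theorem. If $\nu=0$ and $s(0)=s_*$, then $\cE(t_0)/t_0\le Ct_0$ by \eqref{Erough}. Letting $t_0\to0$ gives $\cH\equiv0$.\qed

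\appendix
\section{Auxiliary results}

Let $\Omega_L=(\R/L\mathbb Z)\times\R$, with $L\ge1$. By the Fourier transform, $L^2(\Omega_L;\R^2)$ is the orthogonal sum of the divergence-free fields and the curl-free fields. The curl-free fields are the gradients, lying in $L^2$, of functions on $\Omega_L$.

\subsection{A div--curl problem}

\begin{lemma}\label{hodge}
Let $k$ be measurable, with $1-|A|\le k\le1+|A|$. For one-forms $f,g\in L^2(\Omega_L)$, there is a unique $v\in L^2$ such that $v\times dx+f$ and $k^{-1}v\cdot dx+g$ are closed. It satisfies $\|v\|\le C(A)(\|f\|+\|g\|)$.

If $L=2\pi$, $k=k(s_0)$ and $f,g\in H^\infty(\Omega_0^\pm)$, then $v\in H^\infty(\Omega_0^\pm)$.
\end{lemma}

\begin{proof}
Write $f=\mathsf f\times dx$ and $g=\mathsf g\cdot dx$. The second condition says that $v=-k(\nabla q+\mathsf g)$ for some $\nabla q\in L^2$. The first then says that
\[
\int k\,\nabla q\cdot\nabla\phi=\int(\mathsf f-k\mathsf g)\cdot\nabla\phi\qquad\text{for all }\nabla\phi\in L^2 .
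\]
The Lax--Milgram theorem gives existence, uniqueness and the bound. The last assertion is the classical regularity theorem for transmission problems across a smooth curve \cite[Chapter 4]{McL}, applied on unit pieces of the cylinder and summed.
\end{proof}

The velocity of a configuration $s$ corresponds to $k=k(s)$, $f=0$ and $g=(F(s)-\theta(x_2))\,dx_2$. Here $\theta$ is any smooth function equal to $\pm1$ for $\pm x_2\ge1$.

\subsection{An elliptic estimate}
We use coordinates $\xi$ on $\Omega_L$, with $D_i=\partial/\partial\xi_i$, and we set
\begin{equation}\label{norms}
\begin{gathered}
\|V\|_\cX=\|V\|_{L^2_{\xi_2}H^2_{\xi_1}}+\|V\|_{L^\infty_{\xi_2}H^1_{\xi_1}},\qquad\|V\|_\cY=\|V\|_\cX+\|DV\|_\cX,\\
|f|=\|f\|_\cX+\|df\|_\cX\quad\text{for a one-form }f .
\end{gathered}
\end{equation}
The embedding $H^1_{\xi_1}\subset L^\infty_{\xi_1}$ and the Leibniz rule show that $\cX\subset L^\infty$ and that $\cX$ is an algebra, with constants independent of $L$. The mixed term $D_1V\,D_1V'$ is estimated using $L^\infty_{\xi_2}L^2_{\xi_1}$ and $L^2_{\xi_2}L^\infty_{\xi_1}$. Multiplication by $\phi$ is bounded on $\cX$ if $D_1^j\phi\in L^\infty$ for $j\le2$.

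\begin{lemma}\label{elliptic}
Let $Z$ be a bi-Lipschitz homeomorphism of $\Omega_L$, with $\det DZ\ge1/K$ and $\|D_1^jDZ\|_{L^\infty}\le K$ for $j\le2$. Let $k=k(S(\xi_2))$. If $|f|+|g|<\infty$, there is a unique $V\in L^2$ such that $V\times dZ+f$ and $k^{-1}V\cdot dZ+g$ are closed. It satisfies
\[
\|V\|_\cY\le C(K,A)\big(|f|+|g|\big).
\]
\end{lemma}

\begin{proof}
We change variables by $x=Z(\xi)$ and set $v=V\circ Z^{-1}$. Lemma \ref{hodge} gives existence, uniqueness and the $L^2$ bound.

In the new variables $k$ is Lipschitz, with gradient bounded by $C(K)$. So $\dv v$ is bounded in $L^2$ by $C\|df\|$, and $\curl v$ by $C(\|dg\|+\|v\|)$. Since $\|\nabla v\|^2=\|\dv v\|^2+\|\curl v\|^2$ on the cylinder,
\begin{equation}\label{H1}
\|V\|_{H^1}\le C\big(\|f\|+\|df\|+\|g\|+\|dg\|\big).
\end{equation}

The coefficient $k$ does not depend on $\xi_1$. Hence $D_1V$ solves the same problem with the data
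\[
D_1f+V\times dD_1Z,\qquad D_1g+k^{-1}V\cdot dD_1Z .
\]
The exterior derivatives of these forms involve only $D_1df$, $D_1dg$, $V$, $DV$ and $D_1DZ$. So \eqref{H1}, applied to difference quotients, bounds $D_1V$ in $H^1$. One more differentiation bounds $D_1^2V$ in $H^1$.

It follows that $V$ and $DV$ are bounded in $L^2_{\xi_2}H^2_{\xi_1}$. By the Sobolev embedding in $\xi_2$, $V$ is bounded in $L^\infty_{\xi_2}H^2_{\xi_1}$.

It remains to bound $D_2V$ in $L^\infty_{\xi_2}H^1_{\xi_1}$. The two closedness conditions read
\[
D_2V\times D_1Z=D_1V\times D_2Z+df,\qquad D_2(k^{-1}V)\cdot D_1Z=k^{-1}D_1V\cdot D_2Z+dg ,
\]
where $df$ and $dg$ are identified with their coefficients. Since $|D_1Z|$ is bounded below, they express $D_2V$ in terms of $V$, $D_1V$, $df$ and $dg$. The coefficients in this expression are bounded together with their $D_1$ derivatives. This gives the required bound.
\end{proof}

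\end{document}
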